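\documentclass[a4paper]{article}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\longequation{$$\vcenter\bgroup\advance\hsize by -9em%
\noindent\ignorespaces\refstepcounter{equation}}%
\makeatletter%
\def\endlongequation{\egroup\eqno(\theequation)$$\global\@ignoretrue}
\makeatother

\title{Pure pairs in perfect graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every perfect graph on $n\ge 2$ vertices has two
disjoint sets of $\Omega(n/\log n)$ vertices with either all edges or no
edges between them. This is best possible. It extends Fox's bipartite
analogue of Dilworth's theorem from comparability graphs to all perfect
graphs, for which the previous bound was $n^{1-o(1)}$. The same bound holds
whenever a graph and its complement exclude the induced subdivisions of a
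fixed graph in which the path lengths have prescribed residues, and all
these classes have the Erd\H{o}s--Hajnal property.
\end{abstract}

\section{Introduction}

Graphs are finite and simple throughout, and logarithms have base $2$. We
write $\overline{G}$ for the complement of a graph $G$, and $\alpha(G)$,
$\omega(G)$ and $\Delta(G)$ for its stability number, clique number and
maximum degree; the graph with no vertices has maximum degree $0$. A
\emph{hole} is an induced cycle of length at least four, and an
\emph{antihole} is a hole of the complement. The path on $t$ vertices is
$P_t$. We call $G$ \emph{$J$-free} if it has no induced copy of the graph
$J$.

A graph is \emph{perfect} when chromatic number and clique number agree on
each of its induced subgraphs. By the theorem of Chudnovsky, Robertson,
Seymour, and Thomas \cite{CRST}, these are exactly the graphs with no odd
hole and no odd antihole. We will need only the easy half of this
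statement, that perfect graphs contain neither.

Two disjoint vertex sets $A$ and $B$ form a \emph{complete pair} if all
edges between them are present, an \emph{anticomplete pair} if none is, and
a \emph{pure pair} in either case. The \emph{size} of the pair is
$\min(|A|,|B|)$. Chudnovsky, Esperet, Lemoine, Maceli, Maffray, and Penev
\cite{CELMMP} showed how to construct all graphs with no induced $P_5$ or
$\overline{P_5}$, partly because no such description is known for perfect
graphs. Their operations, like the decompositions of \cite{CRST}, are
defined by pure pairs, but these pairs may be tiny. In this paper we ask how
much structure of this kind \emph{every} perfect graph must have, and we
determine the size of the largest guaranteed pure pair up to a constant
factor. The question has the following background.

-- Many classes have pure pairs of linear size. Bousquet, Lagoutte, and
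Thomass\'e \cite{BLT} proved this for graphs with no induced $P_t$ or
$\overline{P_t}$, and Bonamy, Bousquet, and Thomass\'e \cite{BBT} for graphs
with no long hole or antihole. Chudnovsky, Scott, Seymour, and Spirkl
proved it when $G$ and $\overline{G}$ both exclude a fixed forest
\cite{PP1}, or all subdivisions of a fixed graph \cite{PP2}. Lagoutte and
Trunck \cite{LT} proved it for perfect graphs with no balanced skew
partition.

-- Perfect graphs in general do not. Fox \cite{Fox} showed that for
comparability graphs of partial orders, which are perfect, the right order
of magnitude is $n/\log n$. He conjectured that all perfect graphs have pure
pairs of size $n^{1-o(1)}$, and Scott, Seymour, and Spirkl \cite{PP5} proved
this. As far as we know, no bound of the form $n/(\log n)^{O(1)}$ has been
obtained.

-- A class has the \emph{Erd\H{o}s--Hajnal property} \cite{EH} if its
$n$-vertex members have cliques or stable sets of size $n^a$, for some fixed
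$a>0$. Linear pure pairs in a hereditary class imply this property, and the
results of \cite{BBT,BLT,PP1,PP2} were proved with that aim. The property
is now known for $P_t$-free graphs \cite{HZZ,Ng}. These results do not apply
when we exclude only the holes and antiholes whose length lies in a given
residue class.

We will use the following notation. For $Z\subseteq V(G)$, let $N(Z)$ be the
set of vertices outside $Z$ with a neighbor in $Z$, and let
$N[Z]=Z\cup N(Z)$. The subgraph induced by $Z$ is $G[Z]$, and
$G\setminus Z=G[V(G)\setminus Z]$. The set $Z$ is \emph{connected} if it is
non-empty and $G[Z]$ is connected. The \emph{length} of a path is its number
of edges.

A \emph{pattern} is a quadruple $\mathcal P=(H,F,k,r)$, where $H$ is a graph
with at least one vertex, $F$ is a forest with $V(F)=V(H)$ and
$E(F)\subseteq E(H)$, $k$ is a positive integer, and $r$ assigns a residue
modulo $k$ to each edge in $E(H)\setminus E(F)$. A \emph{$\mathcal
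P$-subdivision} is a graph obtained from $H$ by keeping the edges of $F$ and
replacing every other edge $e$ by a path whose length is at least two and is
congruent to $r(e)$ modulo $k$. A graph is \emph{$\mathcal P$-free} if none
of its induced subgraphs is a $\mathcal P$-subdivision. For example, if $H$
is a triangle, $F$ has no edges, and $r$ takes the values $\ell,0,0$, then
every $\mathcal P$-subdivision is a cycle of length at least six that is
congruent to $\ell$ modulo $k$. With $k=2$ and $\ell=1$, perfect graphs and
their complements are $\mathcal P$-free.

Besides Ramsey's theorem, we rely on three published results. The first is
Fox's construction, which is used only to show that our bounds are sharp.

\begin{theorem}[\cite{Fox}]\label{thm:fox}
For every $\varepsilon\in(0,1)$ and all sufficiently large $n$, there is an
$n$-vertex comparability graph with maximum degree less than $n^\varepsilon$
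and no anticomplete pair of size at least $14n/(\varepsilon\log n)$.
\end{theorem}

The second is R\"odl's theorem, in its usual maximum-degree form.

\begin{theorem}[\cite{Rodl}]\label{thm:rodl}
For every graph $J$ and every $\varepsilon>0$ there is $\gamma\in(0,1]$ such
that every $J$-free graph $G$ has a set $W\subseteq V(G)$ with
$|W|\ge\gamma|V(G)|$ for which $G[W]$ or $\overline{G}[W]$ has maximum
degree at most $\varepsilon|W|$.
\end{theorem}

The third is the rainbow form of the forest theorem of \cite{PP1}; see also
\cite{C5}.

\begin{theorem}[\cite{PP1}]\label{thm:forest}
For every forest $T$ there are positive integers $d$ and $p$ with the
following property. Let $B_1,\ldots,B_p$ be pairwise disjoint sets of
vertices of a graph $G$, each of size at least $w>0$. If $\Delta(G)<w/d$ and
$G$ has no anticomplete pair of size at least $w/d$, then $G$ has an induced
copy of $T$ that lies in $B_1\cup\cdots\cup B_p$ and has at most one vertex
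in each $B_i$.
\end{theorem}

We begin with a structure theorem for arbitrary graphs,
Theorem~\ref{thm:frame}. It says that if a sparse graph has no large
anticomplete pair, then either a few vertices are responsible for its
maximum degree, or it contains a configuration that we call a ``frame'' (see
section~\ref{sec:frames}). In section~\ref{sec:links} we show that a frame
can be used to build a subdivision with any prescribed pattern. Together
these give Theorem~\ref{thm:halve}: if a $\mathcal P$-free graph has maximum
degree at most $h$ and no anticomplete pair of size $h$, then deleting
$O(h)$ vertices halves its maximum degree. From this we deduce that if $G$
and $\overline{G}$ are $\mathcal P$-free, then $G$ has a pure pair of size
$\Omega(n/\log n)$ (Theorem~\ref{thm:main}). Hence the answer for perfect
graphs is $\Theta(n/\log n)$ (Theorem~\ref{thm:perfect}). We also deduce the
Erd\H{o}s--Hajnal property for every pattern (Theorem~\ref{thm:eh}).

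Some of the ingredients have a history. Deleting vertices in rounds until a
degree parameter stops falling is the mechanism of Fox's proof for partial
orders. Connected sets with private neighborhoods are used to close up
cycles in \cite{PP2,PP5}. Trading a loss in size against a gain in sparsity,
as we do for Theorem~\ref{thm:eh}, is in the spirit of \cite{NSS,PT}. The
new point is that a single round in which the maximum degree fails to halve
already supplies many such connected sets, with only a constant-factor loss.

\section{Frames}\label{sec:frames}

A \emph{frame} in a graph $G$ is a sequence $(Z_1,X_1),\ldots,(Z_m,X_m)$ of
pairs of vertex sets such that:
\begin{itemize}
\item each $Z_i$ is connected, and $X_i\subseteq N(Z_i)$;
\item $Z_i\cup X_i$ is disjoint from $N[Z_j]$ whenever $i\ne j$.
\end{itemize}
Thus the $2m$ sets are pairwise disjoint, and $Z_j$ is anticomplete to
$Z_i\cup X_i$ for $i\neq j$. Nothing is assumed about the edges inside
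$X_1\cup\cdots\cup X_m$. The \emph{order} of the frame is $m$, and its
\emph{width} is $\min_i|X_i|$.

\begin{lemma}\label{lem:giant}
Let $h$ be a positive integer, and let $G$ be a graph with no anticomplete
pair of size at least $h$. If $U\subseteq V(G)$ and $|U|\ge 3h$, then some
component of $G[U]$ has more than $|U|-h$ vertices.
\end{lemma}
\noindent{\it Proof.} Suppose that every component of $G[U]$ has fewer than
$h$ vertices. A minimal union of components with at least $h$ vertices then
has fewer than $2h$ vertices. Together with the rest of $U$ it forms an
anticomplete pair of size at least $h$, a contradiction. So some component
has at least $h$ vertices. It is anticomplete to the rest of $U$, which
therefore has fewer than $h$ vertices. $\Box$

\begin{theorem}\label{thm:frame}
For all integers $m\ge1$ and $K\ge2$ there is an integer $b\ge 1$ with the
following property. Let $h$ be a positive integer, let $D$ be a real number,
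and let $G$ be a graph with $\Delta(G)\le D\le h$. Then at least one of the
following holds:
\begin{itemize}
\item $G$ has an anticomplete pair of size at least $h$;
\item there is a set $W$ of at most $bh$ vertices with
$\Delta(G\setminus W)\le D/2$;
\item $G$ has a frame of order $m$ and width at least $Kh$.
\end{itemize}
\end{theorem}
\noindent{\it Proof.} \setcounter{equation}{0}
Put $M=m(48m+1)$, $b=24KM+1$ and $s=2Kh$. Thus $s\ge 4h$ and $bh=12sM+h$.
Assume that the first two outcomes fail. Then, whenever we delete at most
$bh$ vertices, the remaining graph has a vertex of degree more than $D/2$.
In particular $|V(G)|>bh$. We claim that:

\begin{longequation}\label{eq:piece}
For every set $W$ of at most $12s(M-1)$ vertices, there are sets
$Z\subseteq Y\subseteq V(G)\setminus W$ such that $Z$ is connected,
$Y\subseteq N[Z]$, $|Y|\ge s$, $|N[Z]|\le 12s$, and $|Z|<h$.
\end{longequation}
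Proof. We choose disjoint sets $Q_1,Q_2,\ldots$, which we call \emph{stars},
until their union has at least $s+h$ vertices. Suppose that
$Q_1,\ldots,Q_{i-1}$ have been chosen and that their union is still smaller
than this. Then $W\cup Q_1\cup\cdots\cup Q_{i-1}$ has at most $bh$ vertices,
so the graph obtained by deleting it has a vertex of degree more than $D/2$.
Let $Q_i$ consist of this vertex, its \emph{center}, and its neighbors in
that graph. Then
\[
(D+1)/2<|Q_i|\le D+1\le 2h .
\]
Let $U$ be the union of all the stars. We have $s+h\le|U|<s+3h<2s$.

By Lemma~\ref{lem:giant}, $G[U]$ has a component whose vertex set $Y$
satisfies $|Y|\ge s$. Each star is connected, so $Y$ is a union of stars,
say $q$ of them. Since $q(D+1)/2<|Y|<2s$, we have $q(D+1)<4s$. Contracting
each of these stars to a vertex turns $G[Y]$ into a connected graph on $q$
vertices. Choose $q-1$ edges of $G[Y]$ that form a spanning tree of this
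graph, and let $Z$ consist of their ends and the $q$ centers. Every vertex of
a star is equal or adjacent to its center. Hence $Z$ is connected and
$Y\subseteq N[Z]$. Moreover,
\[
|N[Z]|\le|Z|(D+1)\le 3q(D+1)\le 12s .
\]
Finally, $Z$ is anticomplete to $V(G)\setminus N[Z]$, and this set has more
than $bh-12s\ge h$ vertices. So $|Z|<h$. Thus (\ref{eq:piece}) holds.

\medskip

For $i=1,\ldots,M$ in turn, apply (\ref{eq:piece}) with
$W=N[Z_1]\cup\cdots\cup N[Z_{i-1}]$, and call the resulting sets $Z_i$ and
$Y_i$. This is allowed because $|W|\le12s(i-1)$. By construction:

\begin{longequation}\label{eq:forward}
If $j<i$, then $Y_i$ is disjoint from $N[Z_j]$. Consequently
$Y_1,\ldots,Y_M$ are pairwise disjoint, and $Z_1,\ldots,Z_M$ are pairwise
anticomplete.
\end{longequation}

It remains to control the neighbors of $Z_j$ in the earlier sets $Y_i$. For
$i<j$, say that $j$ \emph{spoils} $i$ if $|N[Z_j]\cap Y_i|\ge s/(4m)$. The
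sets $Y_i$ are disjoint and $|N[Z_j]|\le12s$, so each index spoils at most
$48m$ others. Repeatedly select the largest remaining index, and discard it
together with the indices that it spoils. Since $M=m(48m+1)$, we can select
a set $I$ of $m$ indices, none of which spoils another. For $i\in I$, let
\[
X_i=Y_i\setminus\Bigl(Z_i\cup\bigcup_{j\in I,\ j>i}N[Z_j]\Bigr).
\]
Then $X_i\subseteq N(Z_i)$, and
\[
|X_i|\ge s-h-m\cdot\frac{s}{4m}\ge\frac s2=Kh .
\]
By (\ref{eq:forward}) and the definition of $X_i$, the set $Z_i\cup X_i$ is
disjoint from $N[Z_j]$ for all distinct $i,j\in I$. So the pairs
$(Z_i,X_i)$, $i\in I$, form the required frame. $\Box$

\section{Links}\label{sec:links}

In a frame, a vertex of $X_i$ can be joined to a vertex of $X_j$ by a path
that runs through $Z_i$ and $Z_j$ and has no effect on the other sets. We
cannot control the length of such a path. We can, however, arrange that all
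these paths have the same length modulo $k$, and we can do so before their
ends are chosen. The residues are then corrected inside an induced forest.

\begin{theorem}\label{thm:link}
For every pattern $\mathcal P$ there are integers $m\ge1$ and $K\ge2$ with
the following property. Let $h$ be a positive integer, and let $G$ be a
graph with $\Delta(G)\le h$ and with no anticomplete pair of size at least
$h$. If $G$ has a frame of order $m$ and width at least $Kh$, then some
induced subgraph of $G$ is a $\mathcal P$-subdivision.
\end{theorem}
\noindent{\it Proof.} \setcounter{equation}{0}
Let $\mathcal P=(H,F,k,r)$ and $E=E(H)\setminus E(F)$. For each $e\in E$,
name its ends $v_e$ and $v'_e$. Let $T$ be the forest obtained from $F$ by
adding, for each $e\in E$, a new leaf $x_e$ adjacent to $v_e$ and a new
pendant path $R_e$ of length $k$ starting at $v'_e$. Let $d$ and $p$ be
given by Theorem~\ref{thm:forest} for $T$. By Ramsey's theorem, there is an
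integer $m\ge2$ such that for every coloring of the pairs of an $m$-set with
$k$ colors, some $p$-subset has all its pairs of the same color. Put
$K=2m^2+2dk^m$.

Let $(Z_1,X_1),\ldots,(Z_m,X_m)$ be a frame in $G$ of width at least $Kh$.
We first show that:

\begin{longequation}\label{eq:matching}
There are distinct vertices $u_{ij}\in X_i$, for all distinct
$i,j\in\{1,\ldots,m\}$, such that the edges of $G$ between these vertices
are exactly the pairs $u_{ij}u_{ji}$.
\end{longequation}
Proof. Treat the pairs $\{i,j\}$ one at a time, and let $U$ be the set of
vertices chosen so far. Then $|N[U]|\le m^2(h+1)\le2m^2h$. So the sets
$X_i\setminus N[U]$ and $X_j\setminus N[U]$ both have at least $h$ vertices,
and hence there is an edge between them. Take this edge as $u_{ij}u_{ji}$.
Thus (\ref{eq:matching}) holds.

\medskip

From now on $U$ is the set of all the vertices $u_{ij}$. Each set
$X_i\setminus N[U]$ has at least $2dk^mh$ vertices. Let
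$x\in X_i\setminus N[U]$ and $j\ne i$. Both $x$ and $u_{ij}$ have a neighbor
in the connected set $Z_i$, so there is a path from $x$ to $u_{ij}$ with
interior in $Z_i$. Let $S_j(x)$ be a shortest such path; it is induced. By
the pigeonhole principle, there are sets $B_i\subseteq X_i\setminus N[U]$
with $|B_i|\ge2dh$, and residues $\lambda_{ij}$ modulo $k$, such that
$S_j(x)$ has length congruent to $\lambda_{ij}$ for every $x\in B_i$ and
every $j\ne i$.

For $i\ne j$, put $C_{ij}=Z_i\cup Z_j\cup\{u_{ij},u_{ji}\}$. For non-adjacent
vertices $x\in B_i$ and $y\in B_j$, the \emph{link} $L(x,y)$ is the union of
$S_j(x)$, the edge $u_{ij}u_{ji}$, and $S_i(y)$.

\begin{longequation}\label{eq:induced}
The link $L(x,y)$ is an induced path from $x$ to $y$. Its interior lies in
$C_{ij}$, and its length is congruent to $\lambda_{ij}+\lambda_{ji}+1$
modulo $k$.
\end{longequation}
Proof. It is enough to check that $u_{ij}u_{ji}$ is the only edge between
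the disjoint sets $Z_i\cup\{x,u_{ij}\}$ and $Z_j\cup\{y,u_{ji}\}$. By the
definition of a frame, no such edge has an end in $Z_i\cup Z_j$. The
vertices $x$ and $y$ are non-adjacent, and neither has a neighbor in $U$.
Thus (\ref{eq:induced}) holds.

\medskip

The definition of a frame, (\ref{eq:matching}), and the fact that the sets
$B_l$ avoid $N[U]$ also give the following.

\begin{longequation}\label{eq:apart}
If $l\notin\{i,j\}$, then $C_{ij}$ is disjoint from and anticomplete to
$B_l$. If $\{i,j\}\cap\{i',j'\}=\emptyset$, then $C_{ij}$ is disjoint from
and anticomplete to $C_{i'j'}$.
\end{longequation}

Color each pair $\{i,j\}$ with the residue $\lambda_{ij}+\lambda_{ji}+1$. By
the choice of $m$, there is a set $I$ of $p$ indices all of whose pairs have
the same color $\rho$. Apply Theorem~\ref{thm:forest} to the sets $B_i$,
$i\in I$, with $w=2dh$. We obtain an induced copy of $T$ in the union of
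these sets, with at most one vertex in each of them. We identify $T$ with
this copy.

For each $e\in E$, choose $\ell_e\in\{1,\ldots,k\}$ with
$1+\rho+\ell_e\equiv r(e)\pmod k$. Let $y_e$ be the vertex of $R_e$ at
distance $\ell_e$ from $v'_e$, and delete the vertices of $R_e$ beyond
$y_e$. Let $T'$ be the induced forest that remains when this has been done
for all $e$. The vertices $x_e$ and $y_e$ are non-adjacent and lie in
different sets $B_i$, so the link $L(x_e,y_e)$ is defined. By
(\ref{eq:induced}), it is an induced path of length congruent to $\rho$.

Distinct vertices of $T'$ lie in distinct sets $B_i$, and the vertices
$x_e,y_e$ ($e\in E$) are all distinct. Hence, by (\ref{eq:apart}), the
interiors of these links are pairwise disjoint and anticomplete. For the
same reason, the interior of $L(x_e,y_e)$ is disjoint from and anticomplete
to $V(T')\setminus\{x_e,y_e\}$. So the union of $T'$ and the links is an
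induced subgraph of $G$. It is obtained from $H$ by replacing each $e\in E$
with a path of length at least two and congruent to $1+\rho+\ell_e$, that
is, to $r(e)$. This is a $\mathcal P$-subdivision. $\Box$

\section{Halving the maximum degree}\label{sec:halve}

The two preceding sections combine as follows.

\begin{theorem}\label{thm:halve}
For every pattern $\mathcal P$ there is an integer $b\ge1$ with the
following property. Let $h$ be a positive integer, let $D$ be a real number,
and let $G$ be a $\mathcal P$-free graph with $\Delta(G)\le D\le h$. Then
either $G$ has an anticomplete pair of size at least $h$, or there is a set
$W$ of at most $bh$ vertices with $\Delta(G\setminus W)\le D/2$.
\end{theorem}
\noindent{\it Proof.} Take $m$ and $K$ from Theorem~\ref{thm:link}, and then
$b$ from Theorem~\ref{thm:frame}. If $G$ has no anticomplete pair of size at
least $h$, then by Theorem~\ref{thm:link} it has no frame of order $m$ and
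width at least $Kh$. So the second outcome of Theorem~\ref{thm:frame} holds.
$\Box$

\medskip

We now iterate. We allow the size that we ask for to change from round to
round, because our two applications need different choices. For an integer
$\Delta\ge0$, let $t(\Delta)$ be the least integer $t\ge0$ with
$\Delta/2^t<1$. Thus $t(0)=0$, and $t(\Delta)=\lfloor\log\Delta\rfloor+1$ for
$\Delta\ge 1$.

\begin{theorem}\label{thm:rounds}
For every pattern $\mathcal P$ there is $c\in(0,1/12]$ with the following
property. Let $G$ be a $\mathcal P$-free graph with $n\ge2$ vertices and
maximum degree $\Delta\le cn$. Let $t=t(\Delta)$, and let $x_0,\ldots,x_t$
be positive real numbers with sum at most $cn$. Then for some
$j\in\{0,\ldots,t\}$ there is an anticomplete pair $(A,B)$ in $G$ such that
\[
|A|,|B|\ge x_j\qquad\mbox{and}\qquad\Delta(G[A\cup B])\le\Delta/2^j .
\]
\end{theorem}
\noindent{\it Proof.} Let $b$ be as in Theorem~\ref{thm:halve}, and put
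$c=1/(12b)$. Write $D_j=\Delta/2^j$. For $j<t$, let
$h_j=\lceil\max(x_j,D_j)\rceil$. Since $D_j\ge1$ for these $j$, we have
$h_j\le2(x_j+D_j)$.

Start with $G_0=G$. Suppose that $j<t$ and that $G_j$ is an induced subgraph
of $G$ with $\Delta(G_j)\le D_j$. If $G_j$ has an anticomplete pair of size
at least $h_j$, we are done. Otherwise, by Theorem~\ref{thm:halve}, we can
delete at most $bh_j$ vertices from $G_j$ to obtain a graph $G_{j+1}$ with
$\Delta(G_{j+1})\le D_{j+1}$.

We may therefore assume that we reach $G_t$. The number of deleted vertices
is at most
\[
2b\sum_{j<t}(x_j+D_j)\le2b(cn+2\Delta)\le6bcn=n/2 .
\]
Since $D_t<1$, the graph $G_t$ has no edges. It has at least two vertices:
if $\Delta=0$ then $G_t=G$, and otherwise $n\ge1/c\ge12$. Splitting $V(G_t)$
as evenly as possible gives an anticomplete pair of size at least
$|V(G_t)|/3\ge n/6\ge x_t$. So the conclusion holds with $j=t$. $\Box$

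\begin{theorem}\label{thm:sparse}
Let $\mathcal P$ be a pattern, and let $c$ be as in
Theorem~\ref{thm:rounds}. Every $\mathcal P$-free graph with $n\ge2$
vertices and maximum degree $\Delta\le cn$ has an anticomplete pair of size
at least
\[
\frac{cn}{2\log(\Delta+2)} .
\]
\end{theorem}
\noindent{\it Proof.} Let $t=t(\Delta)$, and apply Theorem~\ref{thm:rounds}
with every $x_j$ equal to $cn/(t+1)$. It suffices to check that
$t+1\le2\log(\Delta+2)$. This is clear for $\Delta=0$, and for $\Delta\ge1$
it follows from $2^{t+1}\le4\Delta\le(\Delta+2)^2$. $\Box$

\medskip

For graphs with no odd hole, Theorem~\ref{thm:fox} shows that the dependence
on $\Delta$ is correct for every polynomial degree bound
$\Delta\le n^\varepsilon$.

\section{The main theorem}\label{sec:main}

We now remove the assumption of sparsity, by means of
Theorem~\ref{thm:rodl}. For a pattern $\mathcal P$, let $c$ be as in
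Theorem~\ref{thm:rounds}. Fix one $\mathcal P$-subdivision $J$, and let
$\gamma$ be given by Theorem~\ref{thm:rodl} for $J$ and $\varepsilon=c$.
Every $\mathcal P$-free graph is $J$-free. We keep the notation $c,\gamma$
throughout this section.

\begin{theorem}\label{thm:main}
For every pattern $\mathcal P$ there is $\delta>0$ such that, if $G$ has
$n\ge2$ vertices and both $G$ and $\overline{G}$ are $\mathcal P$-free, then
$G$ has a pure pair of size at least $\delta n/\log n$.
\end{theorem}
\noindent{\it Proof.} Put $\delta=c\gamma/4$. If $\gamma n\le1$, then
$\delta n/\log n\le1$, and any two vertices form a suitable pair. So assume
that $\gamma n>1$. The hypothesis and the conclusion are unchanged by
complementation. Hence, by Theorem~\ref{thm:rodl}, we may assume that there
is a set $W$ with $|W|\ge\gamma n>1$ such that $G[W]$ has maximum degree
$\Delta\le c|W|$. We have $\Delta+2\le n+1\le n^2$. By
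Theorem~\ref{thm:sparse}, $G[W]$ has an anticomplete pair of size at least
$c|W|/(4\log n)\ge\delta n/\log n$. $\Box$

\medskip

Nothing is lost by using the same pattern for $G$ and $\overline{G}$. Given
two patterns, take their disjoint union, with the product of the two moduli
and with arbitrary lifts of the residues. A graph that is free of either of
the original patterns is free of the new one.

For perfect graphs the theorem is sharp.

\begin{theorem}\label{thm:perfect}
There is $\delta>0$ such that every perfect graph on $n\ge2$ vertices has a
pure pair of size at least $\delta n/\log n$. For all sufficiently large
$n$, some perfect graph on $n$ vertices has no pure pair of size at least
$28n/\log n$.
\end{theorem}
\noindent{\it Proof.} For the first statement, apply Theorem~\ref{thm:main}
to the pattern in which $H$ is a triangle, $F$ has no edges, $k=2$, and $r$
takes the values $1,0,0$. Its subdivisions are odd cycles of length at least
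seven, so a perfect graph and its complement are both free of it.

For the second statement, take the graph of Theorem~\ref{thm:fox} with
$\varepsilon=1/2$. It is a comparability graph, and hence perfect. It has no
anticomplete pair of the stated size, and it has no complete pair of that
size because its degrees are less than $\sqrt n$. $\Box$

\medskip

Repeated use of Theorem~\ref{thm:main} alone would give a clique or stable
set of size only $n^{\Omega(1/\log\log n)}$. But Theorem~\ref{thm:rounds}
says more: a pair that is found late, and so may be small, lies in a much
sparser graph. This is enough for a polynomial bound.

\begin{theorem}\label{thm:eh}
For every pattern $\mathcal P$ there is $a>0$ such that, if $G$ has $n\ge1$
vertices and both $G$ and $\overline{G}$ are $\mathcal P$-free, then $G$ has
a clique or a stable set of size at least $n^{a}$.
\end{theorem}
\noindent{\it Proof.} \setcounter{equation}{0}
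For a graph $G$ with $n\ge1$ vertices, define
\[
\varphi(G)=\max\Bigl\{\,n,\ \frac{cn^2}{\Delta(G)+1},\
\frac{cn^2}{\Delta(\overline{G})+1}\,\Bigr\}.
\]
Thus $\varphi(G)=\varphi(\overline{G})$, and $\varphi(G)=1$ when $n=1$. Put
$\beta=c^2\gamma/96$. We claim that:

\begin{longequation}\label{eq:step}
If $n\ge2$ and both $G$ and $\overline{G}$ are $\mathcal P$-free, then $G$
has a pure pair $(A,B)$ of non-empty sets such that $\varphi(G[A])$ and
$\varphi(G[B])$ are at least $\beta\varphi(G)$.
\end{longequation}
Proof. If $\varphi(G)\le1/(c\gamma)$, then $\beta\varphi(G)\le1$ and any two
vertices will do. So assume that $\varphi(G)>1/(c\gamma)$. We first find,
after complementing $G$ if necessary, a set $W$ with $|W|\ge2$ such that the
maximum degree $\Delta$ of $G[W]$ satisfies
\[
\Delta\le c|W|\qquad\mbox{and}\qquad
\frac{c|W|^2}{\Delta+1}\ge\frac{\gamma}{2}\,\varphi(G).
\]
If $\varphi(G)>n$, we may assume that $\varphi(G)=cn^2/(\Delta(G)+1)$. Then
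$\Delta(G)<cn$, and we take $W=V(G)$. If $\varphi(G)=n$, we take $W$ from
Theorem~\ref{thm:rodl}, and we may assume that $\Delta\le c|W|$. In this
case $c|W|\ge c\gamma n>1$. So $|W|\ge2$ and $\Delta+1\le2c|W|$, which gives
$c|W|^2/(\Delta+1)\ge|W|/2\ge\gamma n/2$, as required.

Apply Theorem~\ref{thm:rounds} to $G[W]$ with $x_j=c|W|2^{-j/2}/4$. The sum
of these numbers is less than $c|W|$. We obtain $j\le t(\Delta)$ and an
anticomplete pair $(A,B)$ of size at least $x_j$ with
$\Delta(G[A\cup B])\le\Delta/2^j$. Since $2^j\le2(\Delta+1)$, we have
$\Delta(G[A])+1\le3(\Delta+1)/2^j$. Therefore
\[
\varphi(G[A])\ge\frac{c\,x_j^2\,2^j}{3(\Delta+1)}
=\frac{c^2}{48}\cdot\frac{c|W|^2}{\Delta+1}\ge\beta\varphi(G).
\]
The same holds for $B$. Thus (\ref{eq:step}) holds.

\medskip

Choose $a>0$ with $2\beta^{2a}=1$. We prove by induction on $n$ that
$\alpha(G)\omega(G)\ge\varphi(G)^{2a}$. This is clear for $n=1$. For
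$n\ge2$, let $(A,B)$ be given by (\ref{eq:step}). Because the pair is pure,
one of the parameters $\alpha,\omega$ of $G$ is at least the sum of its
values on $G[A]$ and $G[B]$, and the other is at least their maximum. Hence
\[
\alpha(G)\omega(G)\ge\alpha(G[A])\omega(G[A])+\alpha(G[B])\omega(G[B])
\ge2\bigl(\beta\varphi(G)\bigr)^{2a}=\varphi(G)^{2a}.
\]
Since $\varphi(G)\ge n$, one of $\alpha(G)$ and $\omega(G)$ is at least
$n^a$. $\Box$

\medskip

The triangle pattern from the introduction gives the following special case
of Theorems~\ref{thm:main} and~\ref{thm:eh}.

\begin{theorem}\label{thm:residue}
For all integers $k\ge1$ and $\ell$ there are $\delta,a>0$ with the
following property. If a graph on $n\ge2$ vertices has no hole and no
antihole of length congruent to $\ell$ modulo $k$, then it has a pure pair
of size at least $\delta n/\log n$, and a clique or a stable set of size at
least $n^a$.
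\end{theorem}

By Theorem~\ref{thm:fox}, the logarithm in Theorem~\ref{thm:main} is needed
whenever every $\mathcal P$-subdivision contains an odd hole. It is not
needed when $F=H$ \cite{PP1}, or when $k=1$ and $F$ has no edges \cite{PP2}.
We do not know whether it can be removed for every pattern that has a
bipartite subdivision.

\begin{thebibliography}{99}

\bibitem{BBT}
M.~Bonamy, N.~Bousquet, and S.~Thomass\'e.
The Erd\H{o}s--Hajnal conjecture for long holes and antiholes.
{\it SIAM J. Discrete Math.} 30 (2016), 1159--1164.

\bibitem{BLT}
N.~Bousquet, A.~Lagoutte, and S.~Thomass\'e.
The Erd\H{o}s--Hajnal conjecture for paths and antipaths.
{\it J. Combin. Theory Ser. B} 113 (2015), 261--264.

\bibitem{CELMMP}
M.~Chudnovsky, L.~Esperet, L.~Lemoine, P.~Maceli, F.~Maffray, and I.~Penev.
Graphs with no induced five-vertex path or antipath.
{\it J. Graph Theory} 84 (2017), 221--232.

\bibitem{CRST}
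M.~Chudnovsky, N.~Robertson, P.~Seymour, and R.~Thomas.
The strong perfect graph theorem.
{\it Ann. of Math.} 164 (2006), 51--229.

\bibitem{PP1}
M.~Chudnovsky, A.~Scott, P.~Seymour, and S.~Spirkl.
Pure pairs. I. Trees and linear anticomplete pairs.
{\it Adv. Math.} 375 (2020), 107396.

\bibitem{PP2}
M.~Chudnovsky, A.~Scott, P.~Seymour, and S.~Spirkl.
Pure pairs. II. All subdivisions of a graph.
{\it Combinatorica} 41 (2021), 379--405.

\bibitem{C5}
M.~Chudnovsky, A.~Scott, P.~Seymour, and S.~Spirkl.
Erd\H{o}s--Hajnal for graphs with no 5-hole.
{\it Proc. London Math. Soc.} 126 (2023), 997--1014.

\bibitem{EH}
P.~Erd\H{o}s and A.~Hajnal.
Ramsey-type theorems.
{\it Discrete Appl. Math.} 25 (1989), 37--52.

\bibitem{Fox}
J.~Fox.
A bipartite analogue of Dilworth's theorem.
{\it Order} 23 (2006), 197--209.

\bibitem{HZZ}
S.~Huang, Y.~Zhou, and Y.~Zhou.
The Erd\H{o}s--Hajnal property for paths.
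arXiv:2611.01963, 2026.

\bibitem{LT}
A.~Lagoutte and T.~Trunck.
Clique-stable set separation in perfect graphs with no balanced
skew-partitions.
{\it Discrete Math.} 339 (2016), 1809--1825.

\bibitem{Ng}
T.~H.~Nguyen.
Erd\H{o}s--Hajnal for excluding paths.
arXiv:2610.24887, 2026.

\bibitem{NSS}
T.~Nguyen, A.~Scott, and P.~Seymour.
Induced subgraph density. VII. The five-vertex path.
arXiv:2312.15333, 2023.

\bibitem{PT}
J.~Pach and I.~Tomon.
Erd\H{o}s--Hajnal-type results for monotone paths.
{\it J. Combin. Theory Ser. B} 151 (2021), 21--37.

\bibitem{Rodl}
V.~R\"odl.
On universality of graphs with uniformly distributed edges.
{\it Discrete Math.} 59 (1986), 125--134.

\bibitem{PP5}
A.~Scott, P.~Seymour, and S.~Spirkl.
Pure pairs. V. Excluding some long subdivision.
{\it SIAM J. Discrete Math.} 37 (2023), 2168--2187.

\end{thebibliography}

\end{document}
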